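\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,array}

\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\def\cA{\mathcal A}
\def\cM{\mathcal M}
\def\cT{\mathcal T}
\def\cH{\mathcal H}
\def\cO{\mathcal O}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Jacobians in non-ordinary isogeny classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\bf Keywords}: Jacobians, isogenies, Newton polygons, complete families of curves}
\thanks{{\bf Mathematics Subject Classification (2020)}: 14H40, 14K02, 14H10, 11G20}

\begin{abstract}
Shankar and Tsimerman conjectured that every abelian fourfold over $\bar{\FF}_p$ is isogenous to a Jacobian. We prove this for fourfolds of $p$-rank at most $2$, for every $p$. The same conclusion is obtained for all abelian varieties in three non-supersingular Newton strata of dimension $5$ and three of dimension $6$. As a consequence, in every positive characteristic there are complete non-isotrivial families of smooth curves of genus $4$ and $5$ whose Jacobians are all isogenous to one simple abelian variety. The conjecture remains open for $p$-rank $3$ and $4$.
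\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field. By a Jacobian over $k$ we mean the Jacobian of a stable curve of compact type, that is, a product of Jacobians of smooth curves. The Jacobians of dimension $g\geq2$ form the Torelli locus $\cT_g$, a closed subvariety of codimension
$$c=\frac{(g-2)(g-3)}{2}$$
in the moduli space $\cA_g$ of principally polarized abelian varieties. In particular, every abelian variety of dimension at most $3$ is isogenous to a Jacobian.

A question going back to Katz and Oort asks what happens for $g\geq4$. Over $\bar{\QQ}$ there are abelian varieties isogenous to no Jacobian, by the work of Chai and Oort \cite{CO}, Tsimerman \cite{Ts}, and Masser and Zannier \cite{MZ}. For function fields of characteristic $p$, see \cite{ST2}. Over $\bar{\FF}_p$ a different answer is expected in small dimension: Shankar and Tsimerman \cite{ST1} conjectured that every abelian fourfold over $\bar{\FF}_p$ is isogenous to a Jacobian. Supersingular abelian varieties have this property trivially, since they are isogenous to products of elliptic curves. We know of no other Newton stratum with $g\geq4$ for which it has been established in the literature.

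In characteristic $p$ an isogeny class may contain complete families. The first examples are due to Oort \cite{O1} and Moret-Bailly \cite{MB}, and the general theory is in \cite{RZ,O3}. One expects such a family to meet $\cT_g$ when its dimension is at least $c$. For $g=4$ this is easy, because $\cT_4$ is an ample divisor. For $g\geq5$ a count of dimensions does not suffice, as $\cA_g$ is neither complete nor homogeneous.

Here we settle the question for the following Newton polygons. Let $A$ have dimension $g$ and slopes $s_1\leq\cdots\leq s_{2g}$, and put
$$h(A)=2(s_1+\cdots+s_g)\in\{0,1,\ldots,g\}.$$
We show that $A$ is isogenous to a Jacobian if $g=4$ and $h(A)\geq2$, if $g=5$ and $h(A)\geq4$, and if $g=6$ and $h(A)\geq5$; see Theorem \ref{main} and Table \ref{tab}. The first condition means that the $p$-rank is at most $2$. Over large fields it cannot be weakened; see Proposition \ref{sharp}. We do not prove the full conjecture of \cite{ST1}: our method says nothing about fourfolds over $\bar{\FF}_p$ of $p$-rank $3$ or $4$.

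The proof averages the class of $\cT_g$ over Hecke correspondences, and so reduces the problem to the positivity of a Hodge integral; see Section \ref{hecke}. The tautological part of this class was first computed by Faber \cite{Fa}, and the averaging is in the spirit of Clozel and Ullmo \cite{CU}. We also obtain complete families of smooth curves of genus $4$ and $5$ inside a single simple isogeny class; see Theorem \ref{families}. Finally, all the non-supersingular polygons in Table \ref{tab} occur for smooth curves with simple Jacobian, in every characteristic; see Corollary \ref{polygons}.

\section{Tautological classes}\label{taut}

From now on $k$ has characteristic $p>0$, and $\ell\neq p$ is a fixed prime. Moduli spaces are regarded as stacks, over $k$ unless otherwise stated. A complete subvariety means a complete subvariety of the coarse space. Cohomology has coefficients in $\QQ_\ell$, and Tate twists are omitted.

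Let $\EE$ be the Hodge bundle and $\lambda_i=c_i(\EE)$. The line bundle $\det\EE$ is ample on $\cA_g$. The Torelli map $t:\cM_g^{ct}\to\cA_g$ is a proper morphism of smooth stacks over $\ZZ$ with image $\cT_g$. We put
$$\tau=t_*1\in H^{2c}(\cA_g).$$

Consider the graded ring
$$R_g=\QQ[\lambda_1,\ldots,\lambda_g]\Big/\Big(\big(\textstyle\sum_i\lambda_i\big)\big(\sum_i(-1)^i\lambda_i\big)-1\Big),\qquad \lambda_0=1.$$
The square-free monomials form a basis, $\lambda_g^2=0$, and $R_g/(\lambda_g)=R_{g-1}$. For a polynomial $P$, let $\epsilon_g(P)$ be the coefficient of $\lambda_1\cdots\lambda_g$ in its image in $R_g$, where $\lambda_i=0$ for $i>g$. Then
\begin{equation}\label{eps}
\epsilon_g(\lambda_gP)=\epsilon_{g-1}(P).
\end{equation}

Let $\tilde\cA_g$ be a smooth toroidal compactification \cite{FC}. We use three known facts.
\begin{itemize}
\item[(i)] For $P$ of top degree, $\int_{\tilde\cA_g}P$ is a fixed non-zero multiple of $\epsilon_g(P)$. This is Hirzebruch--Mumford proportionality; see \cite{vdG}.
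\item[(ii)] The locus $V\subset\cA_g$ of $p$-rank zero is complete, of pure codimension $g$, and its class on $\tilde\cA_g$ is a non-zero multiple of $\lambda_g$; see \cite{O1,vdG,EvdG}.
\item[(iii)] The supersingular locus $S_h\subset\cA_h$ is complete, of pure dimension $\lfloor h^2/4\rfloor$ \cite{LiO}. Its class on $\tilde\cA_h$ is a non-zero multiple of
$$\sigma_h=\lambda_h\lambda_{h-2}\lambda_{h-4}\cdots,$$
where the product ends with $\lambda_1$ or $\lambda_2$ \cite{vdGH}.
\end{itemize}

\begin{lemma}\label{V}
There are non-zero constants $\kappa_1,\kappa_2$ such that, for all homogeneous polynomials $P$ and $Q$ in the $\lambda_i$ of degrees $g(g-1)/2$ and $2g-3$,
$$\int_VP=\kappa_1\,\epsilon_{g-1}(P),\qquad \int_V\tau\,Q=\kappa_2\int_{\overline\cM_g}\lambda_g\,Q.$$
\end{lemma}

\begin{proof}
The first formula follows from (i), (ii) and \eqref{eps}.

For the second, choose a normal projective variety $M$ with a generically finite surjection onto $\overline\cM_g$, such that the Torelli map extends to $\tilde t:M\to\tilde\cA_g$. The two semi-abelian schemes pulled back to $M$ agree generically, so they are isomorphic \cite[Prop. I.2.7]{FC}. Hence the two Hodge bundles agree, and $\tilde t^{-1}(\cA_g)$ is the preimage of $\cM_g^{ct}$. The restriction of $\tilde t_*[M]$ to $\cA_g$ is therefore a non-zero multiple of $\tau$. Since $V$ lies in $\cA_g$, the formula follows from (ii) and the projection formula.
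\end{proof}

We shall consider the pairs $(g,h)$ with $g\geq4$, $h<g$ and
$$e:=\lfloor h^2/4\rfloor-c\geq0.$$
There are exactly four of them. For each one we put $\mu=\sigma_h\lambda_{h+1}\cdots\lambda_{g-1}$, so that
\begin{equation}\label{pairs}
\begin{array}{c|cccc}
(g,h)&(4,2)&(4,3)&(5,4)&(6,5)\\ \hline
e&0&1&1&0\\
\mu&\lambda_3\lambda_2&\lambda_3\lambda_1&\lambda_4\lambda_2&\lambda_5\lambda_3\lambda_1
\end{array}
\end{equation}

\begin{lemma}\label{positive}
For each pair in \eqref{pairs} we have $\int_V\tau\lambda_1^e\mu\neq0$.
\end{lemma}

\begin{proof}
By Lemma \ref{V} it is enough to show that $I=\int_{\overline\cM_g}\lambda_g\lambda_1^e\mu$ is positive. This number does not depend on the characteristic, so we work over $\CC$.

The product $\lambda_1^e\mu$ equals $\lambda_{g-1}\lambda_{g-2}$ for the first pair and $\lambda_{g-1}\lambda_{g-3}\lambda_1$ for the other three. By Pieri's rule,
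$$\lambda_g\lambda_1^e\mu-\lambda_g\lambda_{g-1}\lambda_{g-2}$$
is a non-negative combination of Schur polynomials in $\EE$. The Hodge bundle is nef on $\overline\cM_g$ in characteristic zero \cite{Fu}, and Schur polynomials of a nef bundle have non-negative degree \cite{DPS}. Thus
$$I\geq\int_{\overline\cM_g}\lambda_g\lambda_{g-1}\lambda_{g-2}=\frac{1}{2(2g-2)!}\,\frac{|B_{2g-2}|}{2g-2}\,\frac{|B_{2g}|}{2g}>0,$$
where the $B_j$ are the Bernoulli numbers and the equality is from \cite{FP}.
\end{proof}

\section{A complete family inside an isogeny class}\label{family}

For $h<g$, let $\xi_{g,h}$ be the Newton polygon with slopes $0$ and $1$ of multiplicity $g-h$, and slope $1/2$ of multiplicity $2h$. In this section $A$ is a principally polarized abelian variety with Newton polygon $\xi_{g,h}$. We move the supersingular part of its $p$-divisible group along $S_h$, following \cite{RZ,O3}.

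There is an orthogonal decomposition
$$A[p^\infty]=G'\times G'',$$
with $G'$ ordinary of dimension $g-h$ and $G''$ supersingular of dimension $h$. Fix an integer $n\geq3$ prime to $p$. Let $S$ be an irreducible component of the supersingular locus in the moduli scheme $\cA_{h,n}$ with level $n$ structure, and let $B$ be the universal abelian scheme.

The geometric generic fibre of $B$ over $S$ is isogenous to $E^h$, where $E$ is a supersingular elliptic curve \cite{O1}. Let $Y_S$ be the normalization of $S$ in a finite extension over which such an isogeny is defined. By \cite[Prop. I.2.7]{FC}, it extends to an isogeny
$$\phi:E^h\times Y_S\longrightarrow B_{Y_S}.$$
The pull-back of the polarization under $\phi$ is constant, by rigidity. So, for a point $y\in Y_S(k)$, the quasi-isogeny $\phi\circ\phi_y^{-1}$ from $B_y\times Y_S$ to $B_{Y_S}$ respects the polarizations.

There is also a quasi-isogeny $G''\to B_y[p^\infty]$ respecting the polarizations. Indeed, both groups are isogenous to $E[p^\infty]^h$. Their polarizations correspond to non-degenerate Hermitian forms of rank $h$ over the quaternion division algebra over $\QQ_p$, and all such forms are isometric. Composing, and taking the identity on $G'$, we get a quasi-isogeny
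$$\rho:A[p^\infty]\times Y_S\longrightarrow G'_{Y_S}\times B_{Y_S}[p^\infty]$$
which respects the polarizations.

Choose $m$ such that $p^m\rho$ is an isogeny, and let
$$\psi:A\times Y_S\longrightarrow X=(A\times Y_S)/\ker(p^m\rho)$$
be the quotient map. Then $X[p^\infty]\cong G'_{Y_S}\times B_{Y_S}[p^\infty]$. Transport the polarization of $A$ by $p^{-m}\psi$. The resulting quasi-isogeny $X\to X^\vee$ is an isomorphism on the divisible groups at every prime, so it is a principal polarization. The Hodge bundle of $X$ is that of its $p$-divisible group, namely
\begin{equation}\label{hodge}
\EE_X\cong\cO^{\,g-h}\oplus\EE_B .
\end{equation}

Let $Y$ be the disjoint union of the $Y_S$, with the cycle $[Y]=\sum_S[Y_S]/\deg(Y_S/S)$. The abelian schemes $X$ define a morphism $f:Y\to\cA_g$. Its properties are collected in the next statement.

\begin{proposition}\label{leaf}
Let $(g,h)$ be a pair in \eqref{pairs}, and let $A$ be principally polarized with Newton polygon $\xi_{g,h}$. Then $Y$ is projective of pure dimension $c+e$, and every point of $f(Y)$ is isogenous to $A$. Moreover, there is a constant $\kappa\neq0$ such that
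$$\int_{[Y]}f^*P=\kappa\int_VP\mu$$
for every homogeneous polynomial $P$ in the $\lambda_i$ of degree $c+e$.
\end{proposition}

\begin{proof}
Only the formula remains to be proved. By \eqref{hodge}, (i) and (iii), its left-hand side is a fixed non-zero multiple of $\epsilon_h(P\sigma_h)$. Repeated use of \eqref{eps} gives $\epsilon_h(P\sigma_h)=\epsilon_{g-1}(P\mu)$, and Lemma \ref{V} applies.
\end{proof}

\section{Hecke translates of the Torelli locus}\label{hecke}

Let $\cA_g(\ell)$ be the stack of pairs $(X,K)$, where $X$ is a principally polarized abelian scheme and $K\subset X[\ell]$ is Lagrangian. The maps
$$\pi_1(X,K)=X,\qquad\pi_2(X,K)=X/K$$
to $\cA_g$ are finite \'etale over $\ZZ[1/\ell]$, of the same degree $N$. They are interchanged by $(X,K)\mapsto(X/K,X[\ell]/K)$. Put
$$\TT=\frac1N\,\pi_{1*}\pi_2^*.$$

We have $\pi_1^*\EE\cong\pi_2^*\EE$ and $\pi_1^{-1}(V)=\pi_2^{-1}(V)$. Hence, for a cohomology class $\alpha$ and a polynomial $P$ in the $\lambda_i$,
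\begin{equation}\label{invariance}
\TT(\alpha P)=\TT(\alpha)P,\qquad\int_V\TT(\alpha)P=\int_V\alpha P.
\end{equation}

\begin{lemma}\label{average}
There is a polynomial $F$ with rational coefficients and $F(1)=1$ such that $F(\TT)\tau\in H^{2c}(\cA_g)$ is a polynomial in the $\lambda_i$.
\end{lemma}

\begin{proof}
The stack $\cA_g$ has a smooth compactification over $\ZZ$ whose boundary is a relative normal crossings divisor \cite{FC}. Hence its cohomology is the same in characteristics $0$ and $p$. The identification respects $\tau$, $\TT$ and the $\lambda_i$, so we may work over $\CC$, with rational cohomology.

Write $\cA_g(\CC)=\Gamma\backslash\mathbb H_g$, where $\Gamma=\mathrm{Sp}_{2g}(\ZZ)$ and $\mathbb H_g$ is the Siegel upper half-space. Let $\cH$ be the space of $\Gamma$-invariant harmonic $2c$-forms on $\mathbb H_g$ which are square integrable modulo $\Gamma$.

We first show that $\tau$ is represented by an element of $\cH$. Pass to a neat level. Being algebraic, $\tau$ extends to a smooth toroidal compactification. Apply the decomposition theorem \cite{BBD} to the map onto the Satake compactification. All the summands other than the intersection complex are supported on the boundary. Therefore $\tau$ comes from the intersection cohomology of the Satake compactification. By the theorem of Looijenga \cite{Loo} and Saper--Stern \cite{SS}, this group is the $L^2$-cohomology. In particular the latter is finite dimensional, and its classes have harmonic representatives. Averaging over $\Gamma$ gives the required form, and we also see that $\cH$ is finite dimensional.

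The maps $\pi_1,\pi_2$ are local isometries, and they are interchanged by an isometry. So $\TT$ is self-adjoint on $\cH$, and hence semisimple.

Suppose that $\omega\in\cH$ and $\TT\omega=\omega$. Then
$$\langle\pi_1^*\omega,\pi_2^*\omega\rangle=N\|\omega\|^2=\|\pi_1^*\omega\|^2=\|\pi_2^*\omega\|^2,$$
so $\pi_1^*\omega=\pi_2^*\omega$. This says that $\omega$ is invariant under $Z\mapsto\ell Z$. Conjugating the integral translations by powers of this map, we see that $\omega$ is invariant under translation by all symmetric matrices over $\ZZ[1/\ell]$. By continuity it is invariant under all real translations. These translations and $\Gamma$ generate $\mathrm{Sp}_{2g}(\RR)$. Thus $\omega$ is an invariant form on $\mathbb H_g$, and so it is a polynomial in the Chern forms of $\EE$.

Let $U$ be the rational span of the classes $\TT^i\tau$, $i\geq0$. Then $U\otimes\CC$ is a subquotient of $\cH$. It follows that $\TT$ is semisimple on $U$ and that its fixed vectors are polynomials in the $\lambda_i$. The projection of $U$ onto the fixed subspace, which may be zero, has the form $F(\TT)$ with $F$ rational and $F(1)=1$.
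\end{proof}

\begin{proposition}\label{meets}
Let $(g,h)$ be a pair in \eqref{pairs}, and let $A$ be principally polarized with Newton polygon $\xi_{g,h}$. Then $\cT_g$ contains a non-empty complete subvariety of dimension at least $e$ all of whose points are isogenous to $A$.
\end{proposition}

\begin{proof}
Take $f:Y\to\cA_g$ as in Proposition \ref{leaf}, and $F$ as in Lemma \ref{average}. The class $(F(\TT)\tau)\lambda_1^e$ is a polynomial in the $\lambda_i$ of degree $c+e$. Hence Proposition \ref{leaf}, Equation \eqref{invariance} and Lemma \ref{positive} give
$$\int_{[Y]}f^*\big((F(\TT)\tau)\lambda_1^e\big)=\kappa\int_V(F(\TT)\tau)\lambda_1^e\mu=\kappa\int_V\tau\lambda_1^e\mu\neq0.$$
So, for some $i\geq0$, the class $f^*\TT^i(\tau\lambda_1^e)$ has non-zero degree on some component of $Y$.

On that component, perform $i$ times the following operation: pull back along $\pi_1$, and then map to $\cA_g$ by $\pi_2$. We obtain a projective scheme $Y'$ and a morphism $f':Y'\to\cA_g$. All points of $f'(Y')$ are isogenous to $A$, and
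\begin{equation}\label{nonzero}
\int_{Y'}f'^*(\tau\lambda_1^e)\neq0.
\end{equation}

The intersection $Z=f'(Y')\cap\cT_g$ is complete. The class $\tau$ is supported on $\cT_g$, so \eqref{nonzero} shows that $Z$ is not empty. This proves the claim when $e=0$.

Suppose that $e=1$ and that $Z$ is finite. Then some power of $\det\EE$ has a section vanishing nowhere on $Z$. The classes $f'^*\tau$ and $f'^*\lambda_1$ are then supported on disjoint closed sets, so their product is zero. This contradicts \eqref{nonzero}.
\end{proof}

\section{Abelian varieties isogenous to Jacobians}

We now pass from $\xi_{g,h}$ to the polygons above it. The Newton polygon of a $g$-dimensional abelian variety $A$ is symmetric, and its slopes on $[0,g]$ are at most $1/2$. Hence it lies on or above $\xi_{g,h}$ if and only if its height at $g$ is at least $h/2$, that is, if and only if $h(A)\geq h$.

\begin{theorem}\label{main}
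Let $k$ be an algebraically closed field of characteristic $p>0$, and let $A$ be an abelian variety of dimension $g$ over $k$. Suppose that one of the following holds:
\begin{itemize}
\item $g=4$ and $h(A)\geq2$, that is, $A$ has $p$-rank at most $2$;
\item $g=5$ and $h(A)\geq4$;
\item $g=6$ and $h(A)\geq5$.
\end{itemize}
Then $A$ is isogenous to a Jacobian. If $g\in\{4,5\}$ and $h(A)\geq g-1$, then $\cT_g$ contains a complete curve all of whose points are isogenous to $A$.
\end{theorem}

\begin{proof}
Let $(g,h)$ be a pair in \eqref{pairs} with $h(A)\geq h$. We show that the conclusion of Proposition \ref{meets} holds for $A$; this gives both assertions.

After an isogeny we may assume that $A$ is principally polarized. By Oort's theorem \cite{O2}, every point of $\cA_g$ whose Newton polygon lies on or above $\xi_{g,h}$ is in the closure of the locus where the polygon equals $\xi_{g,h}$. So there is a principally polarized abelian scheme $X$ over $R=k[[u]]$ with special fibre $A$, whose generic fibre has Newton polygon $\xi_{g,h}$.

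Let $K$ be the fraction field of $R$. Proposition \ref{meets}, applied over $\bar K$, gives an irreducible complete subvariety $Z\subset(\cT_g)_{\bar K}$ of dimension at least $e$ whose points are isogenous to $X_{\bar K}$. After a finite extension of $R$ we may assume that $Z$ is defined over $K$. Let $\mathcal Z$ be its closure in the minimal compactification of $\cA_g$ over $R$. It is flat and projective over $R$. Its special fibre $Z_0$ is therefore non-empty, projective, and of dimension $\dim Z$.

By flatness, every closed point $z_0$ of $Z_0$ is the specialization of a point $z$ of $Z$ defined over a finite extension of $K$. After a further finite extension, $z$ is represented by a principally polarized abelian variety isogenous to the generic fibre of $X$. This variety has good reduction, and its reduction is isogenous to $A$. Thus $z_0$ lies in $\cA_g$ and is isogenous to $A$. It also lies in $\cT_g$, because the Torelli locus is closed in $\cA_g$ over $R$. Hence any component of $Z_0$ has the required properties.
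\end{proof}

The non-supersingular polygons covered by Theorem \ref{main} are listed in Table \ref{tab}. We write $o$ and $s$ for the polygons of an ordinary and a supersingular elliptic curve. We write $\nu_{a/b}$ for the polygon with slopes $a/b$ and $1-a/b$, each of multiplicity $b$. Products denote direct sums.

\begin{table}[htbp]
\caption{Newton strata in which every abelian variety is isogenous to a Jacobian}\label{tab}
\begin{tabular}{|c|c|c|c|}
\hline $g$ & $h(A)$ & Newton polygons & Complete curve guaranteed \\
\hline $4$ & $2$ & $o^2s^2,\quad o\,\nu_{1/3},\quad \nu_{1/4}$ & no \\
\hline $4$ & $3$ & $o\,s^3,\quad s\,\nu_{1/3}$ & yes \\
\hline $5$ & $4$ & $o\,s^4,\quad s^2\nu_{1/3},\quad \nu_{2/5}$ & yes \\
\hline $6$ & $5$ & $o\,s^5,\quad s^3\nu_{1/3},\quad s\,\nu_{2/5}$ & no \\
\hline
\end{tabular}
\end{table}

In dimension $4$ the list is complete once $k$ is large enough. Any proof of the remaining cases of the conjecture of \cite{ST1} must therefore use special properties of $\bar{\FF}_p$.

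\begin{proposition}\label{sharp}
Suppose that $k$ has transcendence degree at least $10$ over $\FF_p$. Then all abelian fourfolds over $k$ of $p$-rank $r$ are isogenous to Jacobians if and only if $r\leq2$.
\end{proposition}

\begin{proof}
One direction is Theorem \ref{main}. Let $r\in\{3,4\}$, and let $J$ be a Jacobian of $p$-rank $r$. The locus of $p$-rank $r$ in $\overline\cM_4$ has dimension $5+r$ \cite{FvdG}. So $J$ is defined over an algebraically closed subfield $k_0$ of transcendence degree at most $5+r$.

The local-local part of $J[p^\infty]$ has dimension at most $1$, so its finite subgroup schemes are kernels of powers of Frobenius. It follows that every finite subgroup scheme of $J$ is defined over $k_0$. Hence every principally polarized abelian variety isogenous to $J$ is defined over $k_0$.

On the other hand, the locus of $p$-rank $r$ in $\cA_4$ has dimension $6+r\leq10$. It therefore has a $k$-point of transcendence degree $6+r$, and this point is isogenous to no Jacobian.
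\end{proof}

\section{New examples of complete families of smooth curves}

The Jacobian of a compact type curve of genus $g$ can be simple only if the curve is smooth. For simple abelian varieties, Theorem \ref{main} therefore produces smooth curves.

\begin{theorem}\label{families}
Let $A$ be a simple abelian variety over $k$ of dimension $g\in\{4,5\}$, with $h(A)=g-1$. Then there are a smooth projective curve $C$ and a non-isotrivial smooth proper family of genus $g$ curves over $C$ such that the Jacobian of every closed fibre is isogenous to $A$.
\end{theorem}

\begin{proof}
Let $Z\subset\cT_g$ be a complete curve as in Theorem \ref{main}. Its preimage in $\cM_g^{ct}$ is proper and surjects onto $Z$. It is contained in $\cM_g$, because $A$ is simple. Add a level structure of order at least $3$ and prime to $p$, choose a complete curve dominating $Z$, and let $C$ be its normalization. The universal family over $C$ has the stated properties.
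\end{proof}

By a theorem of Lenstra and Oort \cite{LO}, every symmetric non-supersingular Newton polygon is the polygon of a simple abelian variety over $\bar{\FF}_p$. Thus families as in Theorem \ref{families} exist in genus $4$ and $5$ for every $p$. Combining \cite{LO} with Theorem \ref{main} also gives the following.

\begin{corollary}\label{polygons}
For every prime $p$, each Newton polygon in Table {\rm\ref{tab}} occurs for a smooth curve over $\bar{\FF}_p$ with simple Jacobian.
\end{corollary}

\begin{remark}
Li, Mantovan, Pries and Tang \cite{LMPT} realized the polygon $\nu_{2/5}$ by cyclic covers of the projective line of degree $11$, for $p\equiv3,4,5,9\pmod{11}$. Corollary {\rm\ref{polygons}} removes the condition on $p$. An abelian fivefold with this polygon is automatically simple. Hence every such fivefold, including the Jacobians of those covers, is isogenous to the Jacobians of all members of a complete non-isotrivial family of smooth curves.
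\end{remark}

\begin{thebibliography}{99}

\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{CO} C.-L. Chai, F. Oort, \emph{Abelian varieties isogenous to a Jacobian}, Ann. of Math. 176 (2012), 589--635.

\bibitem{CU} L. Clozel, E. Ullmo, \emph{Correspondances modulaires et mesures invariantes}, J. Reine Angew. Math. 558 (2003), 47--83.

\bibitem{DPS} J.-P. Demailly, T. Peternell, M. Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994), 295--345.

\bibitem{EvdG} T. Ekedahl, G. van der Geer, \emph{Cycle classes of the E-O stratification on the moduli of abelian varieties}, in: Algebra, Arithmetic, and Geometry I, Progr. Math. 269, Birkh\"auser, 2009.

\bibitem{Fa} C. Faber, \emph{Algorithms for computing intersection numbers on moduli spaces of curves, with an application to the class of the locus of Jacobians}, in: New Trends in Algebraic Geometry, Cambridge Univ. Press, 1999.

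\bibitem{FvdG} C. Faber, G. van der Geer, \emph{Complete subvarieties of moduli spaces and the Prym map}, J. Reine Angew. Math. 573 (2004), 117--137.

\bibitem{FP} C. Faber, R. Pandharipande, \emph{Hodge integrals and Gromov--Witten theory}, Invent. Math. 139 (2000), 173--199.

\bibitem{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of Abelian Varieties}, Springer, 1990.

\bibitem{Fu} T. Fujita, \emph{On K\"ahler fiber spaces over curves}, J. Math. Soc. Japan 30 (1978), 779--794.

\bibitem{vdG} G. van der Geer, \emph{Cycles on the moduli space of abelian varieties}, in: Moduli of Curves and Abelian Varieties, Vieweg, 1999.

\bibitem{vdGH} G. van der Geer, S. Harashita, \emph{The cycle class of the supersingular locus of principally polarized abelian varieties}, J. Algebraic Geom. (2025).

\bibitem{LO} H. W. Lenstra, F. Oort, \emph{Simple abelian varieties having a prescribed formal isogeny type}, J. Pure Appl. Algebra 4 (1974), 47--53.

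\bibitem{LiO} K.-Z. Li, F. Oort, \emph{Moduli of Supersingular Abelian Varieties}, Lecture Notes in Math. 1680, Springer, 1998.

\bibitem{LMPT} W. Li, E. Mantovan, R. Pries, Y. Tang, \emph{Newton polygons of cyclic covers of the projective line branched at three points}, in: Research Directions in Number Theory, Springer, 2019.

\bibitem{Loo} E. Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. 67 (1988), 3--20.

\bibitem{MZ} D. Masser, U. Zannier, \emph{Abelian varieties isogenous to no Jacobian}, Ann. of Math. 191 (2020), 635--674.

\bibitem{MB} L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\mathbb P^1$}, Ast\'erisque 86 (1981).

\bibitem{O1} F. Oort, \emph{Subvarieties of moduli spaces}, Invent. Math. 24 (1974), 95--119.

\bibitem{O2} F. Oort, \emph{Newton polygon strata in the moduli space of abelian varieties}, in: Moduli of Abelian Varieties, Progr. Math. 195, Birkh\"auser, 2001.

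\bibitem{O3} F. Oort, \emph{Foliations in moduli spaces of abelian varieties}, J. Amer. Math. Soc. 17 (2004), 267--296.

\bibitem{RZ} M. Rapoport, T. Zink, \emph{Period Spaces for $p$-divisible Groups}, Ann. of Math. Stud. 141, Princeton Univ. Press, 1996.

\bibitem{SS} L. Saper, M. Stern, \emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. 132 (1990), 1--69.

\bibitem{ST1} A. N. Shankar, J. Tsimerman, \emph{Unlikely intersections in finite characteristic}, Forum Math. Sigma 6 (2018), e13.

\bibitem{ST2} A. N. Shankar, J. Tsimerman, \emph{Abelian varieties not isogenous to Jacobians over global fields}, Duke Math. J. (2025).

\bibitem{Ts} J. Tsimerman, \emph{The existence of an abelian variety over $\bar{\QQ}$ isogenous to no Jacobian}, Ann. of Math. 176 (2012), 637--650.

\end{thebibliography}

\end{document}
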